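\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{ntheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\Ck}{\mathbb{C}_\kappa}
\newcommand{\Cper}{\mathbb{C}_\infty^{\mathrm{per}}}
\newcommand{\kk}{\Bbbk}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}

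\title[Tarski's problem in positive characteristic]{On Tarski's exponential function problem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the function field analogue of Tarski's exponential function problem: the valued field $\Ci$, equipped with the Carlitz exponential on the unit disc, has a decidable first-order theory. The result is unconditional. It holds more generally for the restricted exponentials of Drinfeld modules with algebraic coefficients, and for the local period matrices of rigid analytically trivial $t$-motives. We prove a zero estimate for solutions of Frobenius difference equations which is uniform in the parameters, and use it to give finite certificates for true existential sentences. Together with a calculation of hyperderivatives, this leads to a complete and recursively enumerable set of axioms.
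\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The subject of this paper is the decision problem for the special functions of function field arithmetic. Having proved that the first-order theory of the real field is decidable, Tarski~\cite{Tarski} asked whether this remains true when the exponential function is added. Wilkie~\cite{Wilkie} proved that the resulting theory is model complete, and Macintyre and Wilkie~\cite{MW} deduced its decidability from Schanuel's conjecture; see also \cite{BG}. (A proof of that conjecture has reportedly been announced in 2026. It plays no role here.) In the non-archimedean setting, Mariaule~\cite{Mariaule} deduced the decidability of the $p$-adic exponential ring from a $p$-adic version of Schanuel's conjecture.

Let $A=\Fq[\theta]$ and $K=\Fq(\theta)$, where $q$ is a power of a prime $p$, and let $\Ci$ be the completion of an algebraic closure of $K_\infty=\Fq((1/\theta))$. The counterpart of the exponential function is the Carlitz exponential~\cite{Carlitz}
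\[
\exp_C(z)=\sum_{i\ge0}\frac{z^{q^i}}{\prod_{0\le j<i}(\theta^{q^i}-\theta^{q^j})}.
\]
The valued field $\Ci$ is decidable by the work of A.~Robinson~\cite{ARob}. If $\exp_C$ is added on all of $\Ci$, then its kernel makes the theory undecidable, as happens for the complex exponential (Remark~\ref{final}). Tarski's problem therefore takes the following form: \emph{is the valued field $\Ci$ with the restriction of $\exp_C$ to the closed unit disc decidable?}

The definable sets of such structures are well understood. Following Denef and van den Dries~\cite{DvdD}, Lipshitz and Z.~Robinson~\cite{LR} and Cluckers and Lipshitz~\cite{CL1,CL2} proved model completeness and quantifier elimination theorems for algebraically closed valued fields with analytic functions. These theorems do not give an algorithm. Indeed, an algorithm must in particular decide whether a given polynomial vanishes at numbers such as $\exp_C(1)$ and $\exp_C(\exp_C(1))$, and this is a question about transcendence.

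On that side, Papanikolas~\cite{Pap}, building on the criterion of Anderson, Brownawell and Papanikolas~\cite{ABP}, determined the transcendence degree of the periods of a $t$-motive over $\overline K$. Denis~\cite{Denis} and Fernandes~\cite{Fernandes} developed Mahler's method in positive characteristic. These results concern algebraic arguments, whereas the solutions of exponential equations are usually transcendental. For Schanuel-type conjectures see \cite{BP}, and for recent functional analogues see \cite[\S6.2]{Kowalski} and \cite{BNS}. We know of no earlier decidability result for the Carlitz exponential, even for existential sentences.

\subsection{The statement of the main result}
We treat a class of functions which is much larger than the one generated by $\exp_C$. Let $X=(X_1,\dots,X_\nu)$, and let $\Theta$ be a square matrix over $\Fq[t,X]$ such that $\Theta(t,0)$ is the identity matrix $I$. We call
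\[
\Psi_\Theta(t,X):=\Theta(t,X)\,\Theta(t,X^q)\,\Theta(t,X^{q^2})\cdots
\]
a \emph{Frobenius product}. Let $\Cper$ be the valued field $\Ci$, with constants for $\theta$ and the elements of $\Fq$, expanded by the entries of $\Psi_\Theta(\theta,x)$ for all $\Theta$. These functions are restricted to $\max_i|x_i|\le|\theta|^{-1}$ and extended by zero.

\begin{ntheorem}[Theorem \ref{main} and Corollary \ref{maincor}]\leavevmode
\begin{enumerate}
\item The first-order theory of $\Cper$ is decidable. Moreover, every formula can be effectively converted into an equivalent existential formula.
\item Take finitely many Drinfeld $\Fq[t]$-modules over $\overline K$, and restrict their exponentials and quasi-periodic functions to a disc $|z|\le|\theta|^N$. The valued field $\Ci$ expanded by these functions has a decidable theory. In particular, the restricted Carlitz exponential field is decidable.
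\end{enumerate}
\end{ntheorem}

The name $\Cper$ refers to the fact that period matrices of rigid analytically trivial $t$-motives are locally definable in it, as functions of the coefficients of the motive (Proposition~\ref{periods}).

\begin{Remark}
The idea of using a transcendence theorem to certify true existential sentences is due to Macintyre and Wilkie~\cite{MW}. The inequality which we need for this purpose is Theorem~\ref{trans}. It applies at transcendental points, and we prove it from scratch.
\end{Remark}

\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes notation and collects elementary facts. In Section~\ref{sec:periods} we express exponentials and period matrices through Frobenius products.

In Section~\ref{sec:zeros} we estimate the zeros of polynomials in the entries of $\Psi_\Theta(t,x)$, uniformly in $x$. A dimension count then gives the transcendence theorem. In Section~\ref{sec:exist} we deduce that the true existential sentences form a recursively enumerable set.

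Section~\ref{sec:full} contains the proof of the main result. We close our functions under Weierstrass division, and use hyperderivatives to turn identities among the resulting series into existential sentences. We then show that these identities, with the obvious inequalities, axiomatize a complete theory.

\section{Valued fields and Frobenius products}\label{sec:prelim}

All absolute values are non-archimedean. The absolute value of a tuple or a matrix is the maximum over its entries, and $\|\cdot\|$ is the Gauss norm. We use basic facts on affinoid algebras from \cite{BGR}. For a complete field $F\supset\Fq$, let $\TT_F=F\langle t\rangle$ be the Tate algebra, and put $\TT=\TT_{\Ci}$. The $k$-th twist of $f=\sum a_it^i$ is $f^{(k)}=\sum a_i^{q^k}t^i$. Matrices are twisted entrywise.

\subsection{Algebraically closed valued fields}\label{sub:acvf}
Let $\cL_0$ be the language of rings with the relation $|x|\le|y|$ and with constants for $\theta$ and $\Fq$. The theory of algebraically closed, non-trivially valued fields eliminates quantifiers in this language; this goes back to \cite{ARob}.

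We shall need an extension of $\Ci$ containing generic points of the unit polydiscs. Let $\kappa$ be an algebraic closure of $\Fq(\gamma_1,\gamma_2,\dots)$, where the $\gamma_i$ are indeterminates. Let $\Ck$ be the completion of an algebraic closure of $\kappa((1/\theta))$. The algebraic closure $\kk$ of $\kappa(\theta)$ in $\Ck$ is a countable dense subfield.

By quantifier elimination, the $\cL_0$-theory of $\Ck$ with constants for the computable valued field $\Fq(\theta,\gamma_1,\gamma_2,\dots)$ is recursively axiomatized. Hence it is decidable and has a decidable model. The algebraic elements of that model form a copy of $\kk$. We fix this presentation of $\kk$. Thus \emph{the truth in $\Ck$ of $\cL_0$-sentences with parameters in $\kk$ is decidable}.

\begin{Lemma}\label{local}
Let $y\in\Ck^N$, and let $Y$ be the smallest closed subvariety over $\kk$ containing $y$. An $\cL_0$-formula with parameters in $\kk$ which holds at $y$ holds at all points of $Y(\Ck)$ sufficiently close to $y$.
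\end{Lemma}
\begin{proof}
We may assume that the formula has no quantifiers. Each polynomial in it either vanishes on $Y$, or is nonzero at $y$ and has constant absolute value near $y$.
\end{proof}

\subsection{Frobenius products}
Let $\Theta\in\Mat_r(\Fq[t,X_1,\dots,X_\nu])$ satisfy $\Theta(t,0)=I$, and let $\delta\ge1$ be an integer bounding the total degrees of its entries. We write $\Psi=\Psi_\Theta$ and $\Xi_k=\Theta(t,X)\cdots\Theta(t,X^{q^{k-1}})$. Then
\begin{equation}\label{feq}
\Psi(t,X)=\Xi_k(t,X)\,\Psi(t,X^{q^k}),\qquad \deg_t\Xi_k\le\delta k,\qquad \deg_X\Xi_k\le\delta q^k .
\end{equation}
If $F$ is complete and $x\in F^\nu$ satisfies $|x|<1$, then $\Psi(t,x)$ converges for all $t$, and we have $\|\Psi(t,x)-I\|<1$ and $\Psi(t,x^{q^k})=\Psi(t,x)^{(k)}$.

If $F\supset K_\infty$ and $|x|\le|\theta|^{-\delta}$, then $|\Theta(\theta,x^{q^j})-I|\le|\theta|^{\delta-1-\delta q^j}\le|\theta|^{-q^j}$. In this case $\Xi_k(\theta,x)$ is invertible and
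\begin{equation}\label{approx}
|\Psi(\theta,x)-\Xi_k(\theta,x)|\le|\theta|^{-q^k}.
\end{equation}

We write $\cL$ for the language of $\Cper$. The same series make $\Ck$ an $\cL$-structure.

\section{Periods as definable functions}\label{sec:periods}

The aim of this section is to locate the classical functions inside $\Cper$. Here ``definable'' means definable in $\Cper$ with parameters in $\overline K$.

\subsection{The Carlitz exponential}
We begin with a case in which everything is explicit.

\begin{example}
For
\[
\Theta=\begin{pmatrix}1&X_2(1-tX_1)\\0&1-tX_1\end{pmatrix}
\quad\text{we have}\quad
\frac{\Psi_{12}}{\Psi_{22}}=\sum_{i\ge0}\frac{X_2^{q^i}}{\prod_{0\le j<i}(1-tX_1^{q^j})}.
\]
Take $\lambda$ with $\lambda^{q-1}=-\theta^{-q}$. For $|z|\le1$, the value at $(t,X_1,X_2)=(\theta,\theta^{-q},\lambda z)$ is
\[
\lambda\sum_{i\ge0}\frac{z^{q^i}}{(\theta-\theta^q)\cdots(\theta-\theta^{q^i})}=\lambda\log_C(z).
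\]
The functions $\log_C$ and $\exp_C$ are mutually inverse bijections of the closed unit disc. Hence both are definable there.
\end{example}

\subsection{Rigid analytic trivializations}
Let $R\subset\overline K(t)$ be the ring of rational functions without poles in the disc $|t|\le|\theta|$, and let $\|\cdot\|_\theta$ be the supremum norm on this disc.

\begin{Proposition}\label{periods}
Let $\Phi_w\in\Mat_r(R[w_1,\dots,w_m])$ and $v\in\Ci^m$. Suppose that $\det\Phi_{v}$ has no zero in $|t|\le|\theta|$, and that $\Upsilon=\Phi_{v}\Upsilon^{(1)}$ for some $\Upsilon\in\GL_r(\TT)$. For $w$ in a sufficiently small closed polydisc around $v$, there is a unique $\Upsilon_w\in\GL_r(\TT)$ such that
\[
\Upsilon_w=\Phi_w\Upsilon_w^{(1)},\qquad\|\Upsilon^{-1}\Upsilon_w-I\|<1 .
\]
It converges at $t=\theta$, and the map $w\mapsto\Upsilon_w(\theta)$ is definable.
\end{Proposition}
\begin{proof}
Two solutions differ by a twist-invariant matrix $U$ with $\|U-I\|<1$. The coefficients of $U$ lie in $\Fq$, so $U=I$.

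Take $G\in\Mat_r(\overline K[t])$ with $\|\Upsilon^{-1}G-I\|<1$, and put $H_w=G^{-1}\Phi_wG^{(1)}$. Then $\|H_w-I\|<1$ for $w$ near $v$, and
\[
\Upsilon_w=G\,H_wH_w^{(1)}H_w^{(2)}\cdots
\]
is the required solution. As $G$ and $H_{v}$ are rational, this formula shows that $\Upsilon$ is analytic and invertible on a disc of some radius $\rho>1$. Then $\Upsilon^{(1)}$ is so on the disc of radius $\rho^q$. Repeated use of $\Upsilon=\Phi_{v}\Upsilon^{(1)}$ shows that $\Upsilon$ is analytic and invertible on $|t|\le|\theta|$.

We may therefore choose $G$ invertible over $R$ and such that $\|H_w-I\|_\theta\le|\theta|^{-1}$ for $w$ near $v$. Let $\Delta\in\overline K[t]$ be a common denominator of $H_w$, without zeros in $|t|\le|\theta|$ and with $\Delta(0)=1$. All coefficients of the polynomials $\Delta-1$ and $\Delta H_w-I$ in $t$ have absolute value at most $|\theta|^{-1}$. Both $\Delta$ and $\Delta H_w$ are specializations of matrices $\Theta=I+\sum_it^i\mathbf X_i$, where the $\mathbf X_i$ are matrices of variables. Finally,
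\[
\Upsilon_w=G\prod_{j\ge0}(\Delta H_w)^{(j)}\Big/\prod_{j\ge0}\Delta^{(j)},
\]
and the denominator does not vanish at $\theta$.
\end{proof}

The equation $\Upsilon^{(-1)}=\Phi\Upsilon$ of a $t$-motive in \cite{ABP,Pap} takes the above form after one twist. Hence the proposition covers period matrices in families. For instance, Carlitz multiple polylogarithms are locally definable by their period interpretation in \cite{Chang}.

\begin{example}\label{drinfeld}
Let $\phi_t=\theta+g_1\tau+\dots+g_r\tau^r$ be a Drinfeld module of rank $r$ over $\overline K$. The Anderson generating function $f_u=\sum_{n\ge0}\exp_\phi(u/\theta^{n+1})t^n$ satisfies
\[
\sum_{j=1}^rg_jf_u^{(j)}=(t-\theta)f_u+\exp_\phi(u),\qquad\sum_{j=1}^rg_jf_u^{(j)}(\theta)=\exp_\phi(u)-u .
\]
Let $\mathbf f_u$ be the column with entries $f_u^{(1)},\dots,f_u^{(r)}$. For a basis $\omega_1,\dots,\omega_r$ of the period lattice, the matrix $(\mathbf f_{\omega_1},\dots,\mathbf f_{\omega_r})$ belongs to $\GL_r(\TT)$; see \cite[\S4.2]{Pellarin} and \cite{CP}. For small $w$, put $u=\log_\phi(w)$ and
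\[
\Upsilon_w=\begin{pmatrix}\mathbf f_{\omega_1}&\cdots&\mathbf f_{\omega_r}&\mathbf f_u\\0&\cdots&0&1\end{pmatrix}.
\]
The identity $(t-\theta^q)f_u^{(1)}=\sum_jg_j^qf_u^{(j+1)}-w^q$ gives $\Upsilon_w=\Phi_w\Upsilon_w^{(1)}$, where $\Phi_w$ has entries in $R[w]$ and determinant $\pm g_r^q/(t-\theta^q)$.

By Proposition~\ref{periods}, the functions $\log_\phi$ and $\exp_\phi$, and the quasi-periodic functions $F_j(u)=f_u^{(j)}(\theta)$ for $1\le j<r$, are definable on a small disc. They are then definable on every disc $|u|\le|\theta|^N$, because $\exp_\phi(\theta u)=\phi_t(\exp_\phi u)$ and $F_j(\theta u)=\theta F_j(u)+\exp_\phi(u)^{q^j}$.
\end{example}

\section{Zeros and values of Frobenius products}\label{sec:zeros}

Our goal in this section is to compare the transcendence degree of the numbers $\Psi(\theta,x)$ with that of the functions $\Psi(t,x)$. Since $x$ may be transcendental, there is no Liouville inequality at $x$, and we need estimates which hold for all $x$. We fix $\Theta$, and write $Z$ for an $r\times r$ matrix of variables.

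\subsection{A polynomial bound for the number of zeros}
For $0\ne f=\sum a_it^i\in\TT_F$, let $z(f)$ be the largest $i$ with $|a_i|=\|f\|$. This is the number of zeros of $f$ in the closed unit disc. The function $z$ extends to a homomorphism from the multiplicative group of the fraction field to $\mathbb Z$. We have $z(f)=z(g)$ whenever $\|f-g\|<\|f\|$. For $D\ge1$ put
\[
\ell=\binom{D+r^2}{r^2},\qquad M(D)=r\delta D\ell^2 .
\]

\begin{Lemma}\label{crude}
Let $F\supset\Fq$ be complete, let $x\in F^\nu$ satisfy $|x|<1$, and let $P\in F[t,Z]$ have total degree at most $D$. If $E=P(t,\Psi(t,x))$ is nonzero, then $z(E)\le M(D)$.
\end{Lemma}
\begin{proof}
We omit $x$ from the notation. Let $\mathbf m(Z)$ be the column of the $\ell$ monomials of degree at most $D$ in the entries of $Z-I$, beginning with $1$. Define $\rho(g)$ by $\mathbf m(gZ)=\rho(g)\mathbf m(Z)$. Then $\rho$ is multiplicative, and its entries are polynomials over $\mathbb F_p$ of degree at most $D$. Write $P=\mathbf h\,\mathbf m$ with a row $\mathbf h\in F[t]^\ell$. Then $E$ is the first entry of the row $\mathbf f=\mathbf h\,\rho(\Psi)$. For $0\le s<\ell$, let $\mathbf F_s$ be the Moore matrix with rows $\mathbf f,\mathbf f^{(1)},\dots,\mathbf f^{(s)}$.

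\emph{Step 1. If $W\neq0$ has the largest norm among the maximal minors of $\mathbf F_s$, then $z(W)\le M(D)$.} By \eqref{feq},
\[
\mathbf f^{(j)}=\mathbf h^{(j)}\rho(\Xi_j^{-1})\rho(\Psi)=(\det\Xi_j)^{-D}\,\mathbf h_j\,\rho(\Psi),
\]
where $\mathbf h_j$ is a row of polynomials of degree at most $D+r\delta jD$. Let $\eta$ be the vector of maximal minors of the matrix with rows $\mathbf h_0,\dots,\mathbf h_s$. Its entries have degree at most $M(D)$. Since $\|\det\Xi_j-1\|<1$ and $\|\rho(\Psi)-I\|<1$, the vector of maximal minors of $\mathbf F_s$ differs from $\eta$ by a vector of norm less than $\|\eta\|$. So $W$ has the same value of $z$ as the corresponding entry of $\eta$.

\emph{Step 2. There is such a minor with $z(E)\le z(W)$.} We construct rows $\mathbf g_j$ over the fraction field of $\TT_F$, starting with $\mathbf g_0=\mathbf f$. Choose an entry $u_j$ of $\mathbf g_j$ of largest norm, in column $i_j$ say. If $i_j=1$ is possible, we make this choice and stop. Otherwise we put
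\[
\mathbf g_{j+1}=\mathbf g_j-u_j(\mathbf g_j/u_j)^{(1)} .
\]
This row vanishes in the columns $i_0,\dots,i_j$. Its first entry satisfies
\[
\|g_{j+1,1}-g_{j,1}\|=\|u_j\|^{1-q}\|g_{j,1}\|^q<\|g_{j,1}\| .
\]
Thus $\|g_{j,1}-E\|<\|E\|$ throughout. In particular no row is zero, the $i_j$ are distinct, and the process stops at some $s<\ell$.

By induction, $\mathbf g_j-\mathbf f$ is a linear combination of $\mathbf f^{(1)},\dots,\mathbf f^{(j)}$. The rows $\mathbf g_j/u_j$ for $0\le j\le s$ have entries of norm at most $1$, and they form a unitriangular matrix in the columns $i_0,\dots,i_s$. Hence they are a basis of the row space of $\mathbf F_s$, and the minor $W$ of $\mathbf F_s$ in these columns is nonzero and has the largest norm.

Replacing the row $\mathbf f$ by $\mathbf g_s$ does not change $W$. Expansion along this row gives $W=\pm g_{s,1}W'$ with $W'\in\TT_F$. Therefore $z(E)=z(g_{s,1})\le z(W)$.
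\end{proof}

Let $Q=q^f$ be the least power of $q$ greater than $M(D)$, and suppose that $\mathbb F_Q\subset F$. A nonzero polynomial of degree less than $Q$ over the residue field cannot vanish on $\mathbb F_Q$. So the lemma gives
\begin{equation}\label{roots}
\|E\|=\max_{\zeta\in\mathbb F_Q}|E(\zeta)| .
\end{equation}
The values $E(\zeta)$ are algebraic functions of $x$. Indeed, for $\zeta\in\mathbb F_Q$ the matrix $Z=\Psi(\zeta,x)$ satisfies
\begin{equation}\label{lang}
Z=\Xi_f(\zeta,x)Z^{[Q]},\qquad|Z-I|<1,
\end{equation}
where $Z^{[Q]}$ is the entrywise $Q$-th power. It is the only solution, since the difference $U$ of two solutions satisfies $|U|\le|U|^Q$ and $|U|<1$. We obtain the following.

\begin{Corollary}\label{fo}
From $\Theta$ and $P\in\kk[t,X,Z]$ one can compute an $\cL_0$-formula with parameters in $\kk$ which, for $x\in\Ck^\nu$ with $|x|<1$, says that the series $P(t,x,\Psi(t,x))$ is zero.
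\end{Corollary}

\subsection{A uniform estimate for Taylor coefficients}
We now improve Lemma~\ref{crude}. As in Bautin's work on limit cycles~\cite{Bautin}, we consider the ideal generated by the Taylor coefficients. Let $\cR=\kappa[[X_1,\dots,X_\nu]]$, with maximal ideal $\mathfrak m$.

\begin{Proposition}\label{sharp}
There is an integer $c\geq1$, depending only on $\Theta$, with the following property. Let $P\in\kappa[t,X,Z]$ have total degree at most $D$, where $D\ge2$, and write
\[
P(t,X,\Psi(t,X))=\sum_{i\ge0}a_it^i,\qquad a_i\in\cR .
\]
Let $x\in\Ck^\nu$ satisfy $0<|x|<1$. If $a_i\in\mathfrak m^N$ and $N\ge D^c$, then
\[
|a_i(x)|\le|x|^{N-D^c}\max_j|a_j(x)| .
\]
\end{Proposition}
\begin{proof}
We may assume that the maximum is nonzero and that $|x_1|=|x|$. Let $b$ be one of the $a_j$ attaining the maximum. The ring $\cR'=\cR[X_l/X_1,\ a_j/b:\ l,j]$ is finitely generated over $\cR$, because $\cR$ is Noetherian. Evaluation at $x$ is defined on $\cR[1/X_1b]$ and maps $\cR'$ into the valuation ring. It therefore suffices to show that $a_i/(bX_1^{N-D^c})$ is integral over $\cR'$.

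The normalization $\cR''$ of $\cR'$ is finite over $\cR'$, since $\cR$ is excellent. Our element lies in $\cR''[1/X_1]$. So we need only check that it has non-negative value under the valuation $w$ of each height one prime $\mathfrak P$ of $\cR''$ containing $X_1$. As $w(a_i)\ge Nw(X_1)$, it is enough to prove
\begin{equation}\label{rees}
w(b)\le D^c\,w(X_1).
\end{equation}

The prime $\mathfrak P$ lies over $\mathfrak m$. By the dimension formula \cite[Theorem 15.6]{Matsumura}, the residue field of $w$ has transcendence degree $\nu-1$ over $\kappa$. It is algebraic over the field generated by the residues of the $X_l/X_1$ and the $a_j/b$.

We apply Lemma~\ref{crude} to the $w$-adic completion of the fraction field of $\cR$, at the point $X$. Put $b_\zeta=\sum_ja_j\zeta^j$ for $\zeta\in\mathbb F_Q$. By \eqref{roots} there is $\zeta_0$ with $w(b_{\zeta_0})=w(b)$. The reduction of $\sum_j(a_j/b_{\zeta_0})t^j$ has degree less than $Q$. By Lagrange interpolation, the residues of all the $a_j/b_{\zeta_0}$ are $\kappa$-linear combinations of those of the $b_\zeta/b_{\zeta_0}$. Hence we can choose $u_1,\dots,u_{\nu-1}$ among the elements $X_l/X_1$ and $b_\zeta/b_{\zeta_0}$ so that their residues are algebraically independent over $\kappa$.

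At most $\nu$ values of $\zeta$, including $\zeta_0$, occur in this choice. Consider the point whose coordinates are $X$, the matrices $Z_\zeta=\Psi(\zeta,X)$ for these $\zeta$, the $u_l$, and $b_{\zeta_0}$. It lies in an affine space of dimension at most $c_0=\nu(r^2+2)$. It satisfies the equations
\[
Z_\zeta=\Xi_f(\zeta,X)Z_\zeta^{[Q]},\qquad b_{\zeta_0}=P(\zeta_0,X,Z_{\zeta_0}),
\]
and, for each $l$, an equation $u_lX_1=X_{l'}$ or $u_lb_{\zeta_0}=P(\zeta,X,Z_\zeta)$. All these have degree at most $(\delta+1)Q$.

The Jacobian matrix of the first set of equations with respect to the $Z_\zeta$ is the identity. Hence, where $X_1b_{\zeta_0}\ne0$, the solution set has finite fibres over the $X$-space. The Zariski closure over $\kappa$ of our point is thus an irreducible component of the solution set, of dimension $\nu$. By B\'ezout's inequality~\cite{Heintz}, its degree is at most $((\delta+1)Q)^{c_0}$. Since $Q\le qM(D)$, this is at most $D^c$ for a suitable $c$.

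Projecting to the $\nu+1$ coordinates $u,X_1,b_{\zeta_0}$, we get a non-trivial relation
\[
\sum_{m,n\le D^c}C_{mn}(u)X_1^mb_{\zeta_0}^n=0
\]
with polynomials $C_{mn}$ over $\kappa$. If $C_{mn}\ne0$, then $w(C_{mn}(u))=0$ by the choice of $u$. Two of the nonzero terms must have the same value, and they have different exponents $n$ because $w(X_1)>0$. This proves \eqref{rees}.
\end{proof}

\subsection{Transcendence degrees}
We need one elementary count.

\begin{Lemma}\label{hilbert}
Let $x,y$ be finite tuples in an extension of $\kappa$, with $\trdeg_\kappa\kappa(x)=e$ and $\trdeg_{\kappa(x)}\kappa(x,y)=e'$. For $N_1\ge N_2\ge1$, the monomials of degree at most $N_1$ in $x$ and at most $N_2$ in $y$ span a $\kappa$-vector space of dimension $O(N_1^eN_2^{e'})$.
\end{Lemma}
\begin{proof}
Choose transcendence bases $x'$ of $\kappa(x)/\kappa$ and $y'$ of $\kappa(x,y)/\kappa(x)$. Choose linear bases $(\alpha_i)$ of $\kappa(x)/\kappa(x')$ and $(\beta_j)$ of $\kappa(x,y)/\kappa(x',y')$, both containing $1$. Let $\Delta_1$ and $\Delta_2$ be common denominators for the matrices of multiplication by the entries of $x$ and of $y$ in these respective bases.

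A monomial in $x$ of degree at most $N_1$ equals $\Delta_1^{-N_1}\sum P_i(x')\alpha_i$ with $\deg P_i=O(N_1)$. A monomial in $y$ of degree at most $N_2$ equals $\Delta_2^{-N_2}\sum P'_j(x',y')\beta_j$ with $\deg P_j'=O(N_2)$. Multiplying these expressions gives the bound.
\end{proof}

\begin{Theorem}\label{trans}
Let $x\in\Ck^\nu$ be algebraic over $\kappa((1/\theta))$, with $|x|\le|\theta|^{-\delta}$. Then
\[
\trdeg_{\kappa(\theta)}\kappa\big(\theta,x,\Psi(\theta,x)\big)\ \ge\ \trdeg_{\kappa(t,x)}\kappa\big(t,x,\Psi(t,x)\big).
\]
\end{Theorem}
\begin{proof}
We may assume that $x\ne0$. Write $d$ and $n$ for the left and right sides, and put $e=\trdeg_\kappa\kappa(x)$. The field $F=\kappa((1/\theta))(x)$ is discretely valued. Let $\varpi$ be a uniformizer, and write $|\theta|=|\varpi|^{-m}$. Let $D$ be large, and let $\mathcal V_D$ be the $\kappa$-vector space of the series $E=P(t,x,\Psi(t,x))$ with $P\in\kappa[t,X,Z]$ of total degree at most $D$. Then $\dim\mathcal V_D\gg D^{e+n+1}$.

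For $j\ge1$ we have $\Psi\equiv\Xi_j$ modulo $\mathfrak m^{q^j}$. In the notation of Proposition~\ref{sharp}, it follows that $a_i\in\mathfrak m^{q^j}$ whenever $i>\delta jD$. Hence there is an integer $L=O(D\log D)$, independent of $P$, such that $a_i\in\mathfrak m^{D^c+i}$ for all $i\ge L$. The proposition gives
\begin{equation}\label{tail}
|a_i(x)|\le|\varpi|^i\|E\|\qquad(i\ge L).
\end{equation}

Let $k$ be the least integer with $q^k>mL$. We claim that $E^{(k)}(\theta)\ne0$ for every nonzero $E\in\mathcal V_D$. As in Mahler's method, we show that one term of the sum
\[
E^{(k)}(\theta)=\sum_ia_i(x)^{q^k}\theta^i
\]
dominates. The term with $i=z(E)$ has absolute value at least $\|E\|^{q^k}$, and the earlier terms are strictly smaller than it because $|\theta|>1$. If $z(E)<i<L$, then $|a_i(x)|\le|\varpi|\,\|E\|$, so the $i$-th term has absolute value at most $|\varpi|^{q^k-mi}\|E\|^{q^k}<\|E\|^{q^k}$. For $i\ge L$ the same conclusion follows from \eqref{tail}. This proves the claim.

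The map $E\mapsto(\det\Xi_k(\theta,x))^DE^{(k)}(\theta)$ is thus injective on $\mathcal V_D$. It is semilinear with respect to an automorphism of $\kappa$, so it preserves dimension. Let $P^{(k)}$ be obtained by raising the coefficients of $P$ to the power $q^k$. Then
\[
E^{(k)}(\theta)=P^{(k)}\big(\theta,\ x^{q^k},\ \Xi_k(\theta,x)^{-1}\Psi(\theta,x)\big).
\]
By \eqref{feq}, the image consists of polynomials of degree $O(Dq^k)$ in $x$ and of degree $O(Dk)$ in $(\theta,\Psi(\theta,x))$. As $q^k=O(D\log D)$, Lemma~\ref{hilbert} gives
\[
D^{e+n+1}\ll(D^2\log D)^e(D\log D)^{d+1-e}=D^{e+d+1}(\log D)^{d+1}.
\]
Letting $D\to\infty$, we obtain $n\le d$.
\end{proof}

\section{Existential sentences}\label{sec:exist}

In this section we prove the following.

\begin{Theorem}\label{exist}
The set of existential $\cL$-sentences with parameters in $\kk$ which are true in $\Ck$ is recursively enumerable.
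\end{Theorem}

A simple example shows the difficulty. The equation $\exp_C(x)=1+x^2/\theta$ has a solution in the unit disc, and a truncation of the series proves this. If we add a second equation in the same unknown, then no truncation can prove that a common solution exists. Theorem~\ref{trans} will show that surplus equations always come from functional identities, and these can be verified by Corollary~\ref{fo}.

\subsection{Certificates}
We introduce new variables for subterms, distinguish whether the arguments of each function lie in its domain, and form a block diagonal sum of the matrices $\Theta$ involved. This effectively turns an existential sentence into a finite disjunction of sentences
\begin{equation}\label{sentence}
\exists x\ \chi(x,\psi(x)),\qquad\psi(x):=\Psi(\theta,x).
\end{equation}
Here $\chi(x,Z)$ is an $\cL_0$-formula with parameters in $\kk$ which implies $|x|\le|\theta|^{-1}$. Put
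\[
\chi^{[k]}(x,Z):=\exists x_0\ \big(x=x_0^{q^k}\wedge\chi(x_0,\Xi_k(\theta,x_0)Z)\big).
\]
By \eqref{feq}, the map $x\mapsto x^{q^k}$ is a bijection from the solutions for $\chi$ to those for $\chi^{[k]}$. So we may assume that $\chi$ implies $|x|\le|\theta|^{-\delta}$. We number the entries of $r\times r$ matrices from $1$ to $r^2$, and put $N=\nu+r^2$.

\begin{definition}
A \emph{certificate} for \eqref{sentence} consists of the following data:
\begin{itemize}
\item integers $k,h\ge0$ and a subset $J\subset\{1,\dots,r^2\}$, with $n$ elements say;
\item $N-n$ polynomials in $\kk[X,Z]$, with common zero set $Y\subset\Ck^N$;
\item polynomials $Q_j\in\kk[t,X,Z_J,Z_j]$ for $j\notin J$;
\item a closed polydisc $\BB=\BB_X\times\prod_j\BB_j\subset\Ck^N$, with a specified centre in $\kk^N$ and with radii in $|\kk^\times|$.
\end{itemize}
With $\xi(x)=\Xi_h(\theta,x)$ and $\varepsilon=|\theta|^{-q^h}$, we require the following.
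\begin{enumerate}
\item[(C1)] On $\BB_X$ we have $|x|\le|\theta|^{-\delta}$ and $\xi_j(x)\in\BB_j$ for all $j$. Each $\BB_j$ has radius at least $\varepsilon$.
\item[(C2)] The formula $\chi^{[k]}$ holds on $Y\cap\BB$.
\item[(C3)] For $(x,Z)\in Y\cap\BB$ and $j\notin J$, the series $Q_j(t,x,\Psi_J(t,x),\Psi_j(t,x))$ is zero, and the polynomial $Q_j(\theta,x,Z_J,\cdot)$ has no root in $\BB_j$ other than $Z_j$.
\item[(C4)] The set $U=\{(x,Z)\in Y\cap\BB:|Z_j-\xi_j(x)|\le\varepsilon\text{ for }j\in J\}$ is non-empty. It is contained in the open polydisc with the same centre and radii as $\BB$.
\end{enumerate}
\end{definition}

By Subsection~\ref{sub:acvf} and Corollary~\ref{fo}, one can decide whether given data form a certificate. Hence Theorem~\ref{exist} follows from Propositions~\ref{sound} and~\ref{complete} below. Note that, by \eqref{approx}, we may replace $\xi$ by $\psi$ in (C1) and (C4).

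\begin{Proposition}\label{sound}
If \eqref{sentence} has a certificate, then it is true in $\Ck$.
\end{Proposition}
\begin{proof}
Let $y_1,\dots,y_N$ be the coordinates which identify $\BB$, with its centre, with the unit polydisc centred at $0$. Let $s=(s_j)_{j\in J}$ be new variables. Let $B$ be the quotient of $\Ck\langle y,s\rangle$ by the $N-n$ equations of $Y$ and the $n$ equations $\theta^{-q^h}s_j=Z_j-\psi_j(x)$. The points of $B$ are those of $U$, so $B\ne0$. Every maximal ideal of $\Ck\langle y,s\rangle$ has height $N+n$, and so $\dim B\ge n$ by Krull's theorem.

By (C4) and the maximum principle, each $y_l$ is topologically nilpotent in $B$. Thus for some $m$ we have $y_l^m=g_l$ in $B$, where $g_l\in\Ck\langle y,s\rangle$ and $\|g_l\|<1$. Substituting these relations repeatedly and using completeness, we see that the monomials in $y$ with all exponents less than $m$ generate $B$ as a $\Ck\langle s\rangle$-module.

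Since $\dim B\ge n$, the finite homomorphism $\Ck\langle s\rangle\to B$ is injective. Hence some point $(x,Z)\in U$ lies over $s=0$, which means that $Z_J=\psi_J(x)$. For $j\notin J$, the value $\psi_j(x)$ lies in $\BB_j$ and is a root of $Q_j(\theta,x,Z_J,\cdot)$. By (C3) it equals $Z_j$. So $Z=\psi(x)$, and (C2) finishes the proof.
\end{proof}

\subsection{Existence of certificates}

\begin{Proposition}\label{complete}
If \eqref{sentence} is true in $\Ck$, then it has a certificate.
\end{Proposition}
\begin{proof}
Among the solutions choose $y=(x,\psi(x))$ such that $d=\trdeg_\kk\kk(y)$ is minimal. Let $Y_0$ be the smallest closed subvariety over $\kk$ containing $y$.

\emph{Step 1. The solution is isolated.} Take a small closed polydisc around $x$, defined over $\kk$. Let $\Sigma$ be the affinoid subset of it given by $(x',\psi(x'))\in Y_0$. By Lemma~\ref{local}, every point of $\Sigma$ is a solution.

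Suppose that $\Sigma$ is infinite. Then it has a component of positive dimension, and near a smooth point of the reduced component we find a non-constant analytic map from a disc to $\Sigma$. Some coordinate $X_l$ is non-constant on this disc. Its image contains a disc, and so it takes a value in $\kk$ at some $x'\in\Sigma$. Then $(x',\psi(x'))$ lies in a proper subvariety of $Y_0$ over $\kk$, contrary to the minimality of $d$.

Hence $\Sigma$ is finite. It is defined by an affinoid algebra over a finite extension of $\kappa((1/\theta))$, and this algebra is finite-dimensional by Noether normalization. Therefore $x$ is algebraic over $\kappa((1/\theta))$.

\emph{Step 2. The functional identities.} Choose $J$ so that $\Psi_J(t,x)$ is a transcendence basis of $\kappa(t,x,\Psi(t,x))$ over $\kappa(t,x)$. Theorem~\ref{trans} gives $n=\#J\le d$. For $j\notin J$, clear denominators in the minimal polynomial of $\Psi_j(t,x)$ over $\kappa(t,x,\Psi_J(t,x))$. We obtain a polynomial over $\kappa$ of the form
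\[
Q_j=R_j\big(t,X,Z_J,Z_j^{p^{e_j}}\big)
\]
which vanishes at $(t,x,\Psi(t,x))$, and such that the derivative of $R_j$ in its last variable takes a nonzero value $\Delta_j(t)$ there.

The entire function $\Delta_j$ has finitely many zeros in $|t|\le|\theta|$. So for large $k$ we have $\Delta_j^{(k)}(\theta)=\Delta_j(\theta^{1/q^k})^{q^k}\ne0$ for all $j\notin J$. Fix such a $k$, and replace $\chi$, $x$, $Q_j$ by $\chi^{[k]}$, $x^{q^k}$, $Q_j^{(k)}$, updating $y$ and $Y_0$ accordingly. The bijection between solutions preserves transcendence degrees, because $\Xi_k(\theta,\cdot)$ is invertible at each solution. Hence $d$ is unchanged and is still minimal, and Step 1 applies to the new point. We now have $\Delta_j(\theta)\ne0$.

\emph{Step 3. Conditions \textup{(C2)} and \textup{(C3)}.} The localization of $\kk[X,Z]$ at the ideal of $Y_0$ is regular of dimension $N-d\le N-n$. So there are $N-n$ polynomials whose zero set $Y$ agrees with $Y_0$ near $y$. By Lemma~\ref{local} and Corollary~\ref{fo}, condition (C2) and the first half of (C3) hold for every small $\BB$ containing $y$.

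The polynomial $Q_j(\theta,X,Z_J,Z_j)$ vanishes on $Y_0$. Moreover,
\[
Q_j(\theta,X,Z_J,Z_j)-Q_j(\theta,X,Z_J,Z_j')=(Z_j-Z_j')^{p^{e_j}}\,\widetilde R_j(X,Z_J,Z_j,Z_j'),
\]
where the polynomial $\widetilde R_j$ takes the nonzero value $\Delta_j(\theta)$ at $(x,\psi_J(x),\psi_j(x),\psi_j(x))$. This gives the second half of (C3) for small $\BB$.

\emph{Step 4. Conditions \textup{(C1)} and \textup{(C4)}.} Shrink $\BB_X$ so that it lies in $|X|\le|\theta|^{-\delta}$, contains no point of $\Sigma$ other than $x$, and satisfies $\psi_j(\BB_X)\subset\BB_j$ for all $j$. Choose the centre of $\BB$ in $\kk^N$ so close to $y$ that $y$ lies in the open polydisc.

By (C3), a point $(x',Z)$ of $Y\cap\BB$ with $Z_J=\psi_J(x')$ satisfies $Z=\psi(x')$, and so it equals $y$. The complement of the open polydisc in $Y\cap\BB$ is a union of $N$ affinoids. On each of them the functions $Z_j-\psi_j$ for $j\in J$ have no common zero. They therefore generate the unit ideal, and their maximum is bounded away from zero. Hence (C1) and (C4) hold for all large $h$.
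\end{proof}

\section{The full first-order theory}\label{sec:full}

Our remaining task is to pass from existential sentences to arbitrary ones. We use Weierstrass systems and analytic structures in the sense of \cite{DvdD,CL1,CL2}. We give direct proofs of the properties needed, since our system must be effectively presented.

\subsection{A Weierstrass system}
Put $\Lambda=\{\theta^a:a\in\mathbb Z[1/p]\}$ and $\Lambda_0=\{\lambda\in\Lambda:|\lambda|<1\}$, and let
\[
\cT_n=\bigcup_{N\ge0}\Fq((\theta^{-1/p^N}))\langle X_1,\dots,X_n\rangle .
\]
We call $f\in\cT_n$ \emph{regular of degree $d$} if $\|f\|\le1$ and the reduction $\bar f\in\Fq[X]$ is monic of degree $d$ in $X_n$. In this case the Weierstrass division theorem says that every $g\in\cT_n$ can be written uniquely as
\begin{equation}\label{division}
g=Qf+\rho,\qquad\rho=\sum_{i<d}\rho_iX_n^i,\qquad Q\in\cT_n,\quad\rho_i\in\cT_{n-1},
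\end{equation}
and that $\|Q\|,\|\rho\|\le\|g\|$.

\begin{definition}\label{system}
Let $(\cA_n)_{n\ge0}$ be the smallest family of subrings $\cA_n\subset\cT_n$ with the following properties. It contains $\Fq$, $\Lambda$, the variables, and the entries of all the matrices $G_\Theta(X):=\Psi_\Theta(\theta,X/\theta)$. It is closed under adding and permuting variables. If $f,g\in\cA_n$ in \eqref{division}, then $Q\in\cA_n$ and $\rho_i\in\cA_{n-1}$.
\end{definition}

We record four consequences.
\begin{enumerate}
\item[(W1)] If $f\in\cA_m$ and $g_1,\dots,g_m\in\cA_n$ have norm at most $1$, then $f(g)\in\cA_n$. Moreover $f(Y)-f(g(X))=\sum_i(Y_i-g_i(X))Q_i$ with $Q_i\in\cA_{n+m}$ and $\|Q_i\|\le\|f\|$. To see this, divide successively by the $Y_i-g_i$.
\item[(W2)] The Taylor coefficients of an element of $\cA_n$ with respect to some of the variables belong to the system. To see this, divide by powers of the variables.
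\item[(W3)] A regular $f\in\cA_n$ is the product of a unit of $\cA_n$ of norm $1$ and a monic polynomial in $\cA_{n-1}[X_n]$ of norm $1$. Indeed, regular elements of degree $0$ are units, and the quotient of $X_n^d$ by $f$ is such an element.
\item[(W4)] The ring $\cA_0$ is a henselian field. Inverses exist by (W3) and (W1). If $f=c_0+X+c_2X^2+\cdots$ is a polynomial of norm $1$ with $0<|c_0|<1$, then $c_0^{-1}f(c_0X)$ is regular of degree $1$, and (W3) gives the required root.
\end{enumerate}
By a \emph{shear} we mean a substitution $X_i\mapsto X_i+X_n^{N^{n-i}}$ for $i<n$. For $n\ge1$ and $N$ large, a shear turns a given nonzero element of $\cA_n$ into a constant multiple of a regular element.

\begin{Lemma}\label{noether}
Let $f=\sum_\mu f_\mu(W)X^\mu\in\cA_{m+n}$, where $W=(W_1,\dots,W_m)$. There are a finite set $J$ of multi-indices and elements $g_\mu\in\cA_{m+n}$ with $\|g_\mu\|<1$ such that
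\[
f=\sum_{\mu\in J}f_\mu(W)\,(X^\mu+g_\mu).
\]
\end{Lemma}
\begin{proof}
Ideals of Tate algebras are finitely generated and closed. By the open mapping theorem, all the $f_\mu$ are combinations of finitely many of them, with coefficients tending to $0$. This gives the identity with $g_\mu\in\cT_{m+n}$. It remains to prove the following assertion: \emph{a solution in $\cT_n$ of a finite linear system over $\cA_n$ is a limit of solutions in $\cA_n$.}

For $n=0$ this holds because $\cA_0$ is a dense subfield of $\cT_0$. Let $n\ge1$. By Cramer's rule, a solvable system of rank $s$ is equivalent, after renumbering the unknowns, to one of the form
\[
\Delta y_i=b_i-\sum_{j>s}a_{ij}y_j\qquad(i\le s),\qquad\Delta\ne0 .
\]
After a shear and a scaling, $\Delta$ is regular, of degree $d$ say. For $j>s$ write $y_j=\Delta z_j+\sum_{l<d}y_{jl}X_n^l$. Remainders in \eqref{division} are $\cT_{n-1}$-linear. Hence the divisibility of the right sides by $\Delta$ is a linear system over $\cA_{n-1}$ in the $y_{jl}$. We approximate the $y_{jl}$ by induction and the $z_j$ by polynomials over $\cA_0$. The $y_i$ with $i\le s$ are then obtained by division.
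\end{proof}

\begin{Lemma}\label{over}
If $f\in\cA_n$, then $f(X/\lambda)\in\cA_n$ for all $\lambda\in\Lambda_0$ with $|\lambda|$ sufficiently close to $1$. Moreover $\|f(X/\lambda)\|\to\|f\|$ as $|\lambda|\to1$.
\end{Lemma}
\begin{proof}
The second assertion follows from the first. By (W1), once the first assertion holds for one $\lambda$, we may divide the variables by any elements of $\Lambda_0$ of absolute value at least $|\lambda|$. We show that the elements with this property satisfy the conditions of Definition~\ref{system}. For the generators, we have
\[
G_\Theta(X/\lambda)=\Theta\big(\theta,X/(\theta\lambda)\big)\,G_\Theta(\theta^{1-q}\lambda^{-q}X^q).
\]
Of the operations, only division needs an argument. Suppose that $f$ and $g$ in \eqref{division} have the property. Take $N>\deg\bar f$. Let $\sigma$ be the substitution which divides $X_n$ by $\lambda^N$ and the other variables by $\lambda$. For $|\lambda|$ close to $1$, the series $\lambda^{Nd}\sigma(f)$ has reduction $X_n^d$. Divide $\sigma(g)$ by it, with quotient $Q'$ and remainder $\rho'$. Undoing $\sigma$ and using uniqueness, we find $\sigma(Q)=\lambda^{Nd}Q'$ and $\sigma(\rho)=\rho'$. So $Q$ and the $\rho_i$ have the property.
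\end{proof}

\subsection{Hyperderivatives and the identity problem}
A \emph{description} of $f\in\cA_n$ is a finite construction of $f$ by the steps in Definition~\ref{system}. From a description we can compute an $N$ such that $f$ has coefficients in $\Fq((\theta^{-1/p^N}))$, and we can compute polynomial approximations to $f$ of any precision. For a division step, one repeats Euclidean division by the reduction of the divisor; each round multiplies the error by at most $|\theta|^{-1/p^N}$. Consequently the conditions ``$\|f\|\le1$'' and ``$f$ is regular of degree $d$'' are decidable, and so is the set of descriptions.

The hyperderivative $\partial^\alpha f$ is the coefficient of $Y^\alpha$ in $f(X+Y)$. The next argument follows van den Dries~\cite{vdD} and Lipshitz and Robinson~\cite{LR}.

\begin{Lemma}\label{definable}
From a description of $f$ and a multi-index $\alpha$, one can compute an existential $\cL$-formula which defines the graph of $\partial^\alpha f$ on the closed unit polydisc, both in $\Ci$ and in $\Ck$.
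\end{Lemma}
\begin{proof}
We use induction on the description. Constants and variables are clear, and ring operations are handled by the Leibniz rule. If $q^k$ exceeds the total order of $\alpha$, then \eqref{feq} gives
\[
\partial^\alpha\Psi(\theta,X)=(\partial^\alpha\Xi_k)(\theta,X)\,\Psi(\theta,X^{q^k}).
\]
This settles the case of $G_\Theta$.

Consider \eqref{division}, and write $\partial_n^i$ for hyperderivatives in $X_n$. For each $x'$ in the unit polydisc, $f(x',X_n)$ has exactly $d$ zeros in the unit disc, counted with multiplicity. Thus $\rho(x',X_n)$ is the unique polynomial of degree less than $d$ with the following property: there are a partition $d=m_1+\dots+m_s$ and distinct $y_1,\dots,y_s$ in the unit disc such that
\[
\partial_n^if(x',y_j)=\partial_n^i(g-\rho)(x',y_j)=0\qquad(i<m_j).
\]
This is an existential definition of the $\rho_i$. At every point, $f$ vanishes to order at most $d$ in $X_n$. Hence the linear equations
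\[
\partial_n^i(g-\rho)=\sum_{j\le i}\partial_n^jQ\cdot\partial_n^{i-j}f\qquad(i\le l+d)
\]
in the unknowns $\partial_n^jQ$ determine the value of $\partial_n^lQ$. So this value is existentially definable too. We have used only the hyperderivatives of $f$ and $g$ in $X_n$.

For a multi-index $\alpha$ in the other variables, the identity
\[
\partial^\alpha g-\sum_{\beta\le\alpha,\ \beta\ne\alpha}\partial^\beta Q\,\partial^{\alpha-\beta}f=(\partial^\alpha Q)f+\partial^\alpha\rho
\]
is again a division by $f$. Applying the previous paragraph to it, we conclude by induction on $\alpha$.
\end{proof}

\begin{Proposition}\label{identity}
The set of descriptions of the zero series is recursively enumerable.
\end{Proposition}
\begin{proof}
For $f\in\cA_n$ we have $|f(\gamma_1,\dots,\gamma_n)|=\|f\|$ in $\Ck$. So $f=0$ if and only if $f(\gamma_1,\dots,\gamma_n)=0$. By Lemma~\ref{definable} this is an existential sentence with parameters in $\kk$, and Theorem~\ref{exist} applies.
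\end{proof}

\subsection{The axioms}
Let $\cL^+$ be obtained from $\cL_0$ by adding a function symbol for each description.

\begin{definition}
Let $T$ be the $\cL^+$-theory which makes the following assertions about a field $F$ with valuation ring $\cO$.
\begin{enumerate}
\item[(T1)] $F$ is an algebraically closed valued field, and $|\theta|>1$.
\item[(T2)] Each $n$-ary symbol vanishes outside $\cO^n$, and descriptions of the same series give the same function. The resulting map from $\cA_n$ to the ring of functions $\cO^n\to F$ is a ring homomorphism. It respects the constants of $\cL_0$, sends $X_i$ to the $i$-th coordinate, and commutes with adding and permuting variables.
\item[(T3)] If $\|f\|\le1$, then $f(\cO^n)\subset\cO$.
\end{enumerate}
\end{definition}

The field $\Ci$ is a model of $T$, and $T$ is recursively enumerable by Proposition~\ref{identity}. In any model, (W1) shows that composition of series corresponds to composition of functions. The map $\cA_0\to F$ is an embedding of valued fields, since $\|c\|<1$ implies $\|\theta c^N\|\le1$ for some $N$.

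The valuation of a model may have higher rank, and it is convenient to coarsen it. Put
\[
V=\{x\in F:\lambda x\in\cO\text{ for all }\lambda\in\Lambda_0\}.
\]
This is a valuation ring containing $\cO$, with maximal ideal $\mathfrak p=\bigcup_{\lambda\in\Lambda_0}\lambda V$. Its residue field $\overline V$ has the valuation ring $\cO/\mathfrak p$.

For $f\in\cA_n$ and $x\in V^n$, we define $f(x)$ to be the value of $f(X/\lambda)$ at $\lambda x$, with $\lambda$ as in Lemma~\ref{over}. By (W1) this is independent of $\lambda$ and extends the function on $\cO^n$. The homomorphism properties in (T2) persist. The limit in Lemma~\ref{over} shows that $f(V^n)\subset V$ if $\|f\|\le1$, and hence that $f(V^n)\subset\mathfrak p$ if $\|f\|<1$. So composition is respected on $V^n$ as well. If $\|f\|\le1$, then the residue of $f(x)$ in $\overline V$ is $\bar f(\bar x)$.

Now let $F_1\subset F_2$ be models of $T$, and attach the subscripts $1$ and $2$ to the objects above. Let $S_n^\circ$ be the ring of functions
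\[
V_2^n\to V_2,\quad x\mapsto f(c,x)\qquad(m\ge0,\ c\in V_1^m,\ f\in\cA_{m+n},\ \|f\|\le1),
\]
and put $S_n=F_1\cdot S_n^\circ$. Reduction gives a surjective homomorphism $S_n^\circ\to\overline V_1[X]$.

\begin{Lemma}\label{rings}
Let $0\ne h\in S_n$.
\begin{enumerate}
\item If $n\ge1$, then after a shear we have $h=\beta u\omega$. Here $\beta\in F_1^\times$, $u$ is a unit of $S_n^\circ$, and $\omega\in S_{n-1}^\circ[X_n]$ is monic. Every element of $S_n^\circ$ is congruent modulo $\omega S_n^\circ$ to a polynomial over $S_{n-1}^\circ$ of degree less than $\deg\omega$.
\item The function $h$ does not vanish identically on any class of $V_1^n$ modulo $\mathfrak p_1$.
\item The ring $S_n^\circ$ is an integrally closed domain.
\end{enumerate}
\end{Lemma}
\begin{proof}
As $S_0^\circ=V_1$, we may assume that $n\ge1$.

(1) We may assume that $h=f(c,\cdot)$. Apply Lemma~\ref{noether} to $f$. Among the $\mu\in J$ for which $f_\mu(c)$ is largest for the valuation of $V_1$, let $\mu_0$ be the lexicographically last. Put $\beta=f_{\mu_0}(c)$, which is nonzero. The quotients $f_\mu(c)/\beta$ lie in $V_1$. For $\mu>\mu_0$ they lie in $\lambda V_1$ for some $\lambda\in\Lambda_0$. Taking these quotients, divided by $\lambda$ in the second case, as new parameters, we get $h=\beta f^*(c^*,\cdot)$, where $\|f^*\|=1$ and
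\[
\overline{f^*}=X^{\mu_0}+\sum_{\mu\in J,\ \mu<\mu_0}W_\mu X^\mu .
\]
A shear in $X$ makes $f^*$ regular. Now apply (W3) and \eqref{division}.

(2) A shear permutes the classes. By (1), once $x_1,\dots,x_{n-1}$ are fixed, $h$ has only finitely many zeros $x_n$.

(3) In the proof of (1), the reduction of $h/\beta$ is a nonzero polynomial over the infinite field $\overline V_1$. It follows that $S_n$ is a domain, and that $S_n^\circ$ consists of all elements of $S_n$ with values in $V_2$.

Let $\varphi$ be an element of the fraction field which is integral over $S_n^\circ$. By (1), after a shear we have $\varphi=Q+\rho/\omega$, with $Q\in S_n$ and with $\rho\in S_{n-1}[X_n]$ of degree less than $\deg\omega$. Fix $x'\in V_2^{n-1}$. The rational function $\rho(x',\cdot)/\omega(x',\cdot)$ is bounded on $V_2$ away from the roots of the denominator, and all these roots lie in $V_2$. So it has no poles, and it is zero for reasons of degree. Thus $\varphi=Q\in S_n$. By integrality its values lie in $V_2$, and so $\varphi\in S_n^\circ$.
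\end{proof}

\begin{Proposition}\label{mc}
The theory $T$ is model complete.
\end{Proposition}
\begin{proof}
By Robinson's test, it suffices to show that $F_1$ is existentially closed in $F_2$. We may replace the pair by an ultrapower. We can then assume that $\overline V_1$ is non-trivially valued, as the class of the sequence $(\theta^{-1/p^N})_N$ shows.

Take a solution in $F_2$ of a quantifier-free formula over $F_1$. Introduce variables for subterms and for the quotients occurring in valuation inequalities, and invert those variables whose values lie outside $\cO_2$. This reduces the problem to the following statement.

\emph{Given $a\in\cO_2^n$ and $g\in S_n^\circ$ with $g(a)\ne0$, there is $b\in\cO_1^n$ such that $g(b)\ne0$, every $h\in S_n^\circ$ vanishing at $a$ vanishes at $b$, and $|b_i|<1$ whenever $|a_i|<1$.}

The valued field $\overline V_1$ is existentially closed in $\overline V_2$. So there is a point $\bar b\in\overline V_1^{\,n}$ which satisfies all polynomial equations of $\bar a$ over $\overline V_1$, together with the required inequalities $|\bar b_i|\le1$ and $|\bar b_i|<1$. Every lift of $\bar b$ to $V_1^n$ satisfies the same inequalities. It remains to find a lift which satisfies the conditions on $g$ and $h$.

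Let $B\subset V_2$ be the image of $S_n^\circ$ under evaluation at $a$. Apply Lemma~\ref{rings}(1) repeatedly to elements vanishing at $a$, and transport $a$ and $\bar b$ by the shears. We find $d\le n$ such that $S_d^\circ\to B$ is injective and finite. Since $B$ is a domain, the ideal $g(a)B$ contains a nonzero element $g_0$ of $S_d^\circ$. By Lemma~\ref{rings}(2), choose $y\in V_1^d$ lifting $(\bar b_1,\dots,\bar b_d)$ with $g_0(y)\ne0$. Let $\mathfrak q\subset S_d^\circ$ be the kernel of evaluation at $y$.

By the choice of $\bar b$, the map $h\mapsto\bar h(\bar b)$ factors through $B$. Its kernel in $B$ is a maximal ideal $\mathfrak M$ containing $\mathfrak q$. By Lemma~\ref{rings}(3) and the going-down theorem, there is a prime $\mathfrak Q\subset\mathfrak M$ lying over $\mathfrak q$. The domain $B/\mathfrak Q$ is integral over $S_d^\circ/\mathfrak q=V_1$. Since $F_1$ is algebraically closed, it equals $V_1$.

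We obtain a homomorphism of $V_1$-algebras $\sigma:S_n^\circ\to B\to V_1$. Put $b_i=\sigma(X_i)$. Division by the $X_i-b_i$, as in (W1), shows that $\sigma(h)=h(b)$ for all $h$. So $h(a)=0$ implies $h(b)=0$. The point $b$ lifts $\bar b$ because $\mathfrak M/\mathfrak Q=\mathfrak p_1$. Finally $g(b)$ divides $g_0(y)$, and so it is nonzero.
\end{proof}

\begin{Proposition}\label{compl}
The theory $T$ is complete.
\end{Proposition}
\begin{proof}
Let $F$ be a model, and let $F_0$ be the algebraic closure of $\cA_0$ in $F$. By (W4), the valued field $F_0$ does not depend on $F$, up to isomorphism over $\cA_0$. Also, each coordinate $a_i$ of a point $a\in(F_0\cap\cO)^n$ is a root of a monic polynomial $P_i$ over $\cA_0$ of norm $1$.

Divide $f\in\cA_n$ successively by the $P_i(X_i)$. The remainder $\rho$ is a polynomial over $\cA_0$, and $f(a)=\rho(a)$. Thus $F_0$ is a substructure whose isomorphism type does not depend on $F$. It is a model of $T$, so by Proposition~\ref{mc} it is an elementary substructure of $F$.
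\end{proof}

\subsection{Decidability result and some remarks}

\begin{Theorem}\label{main}
The theory of $\Cper$ is decidable. Every $\cL$-formula can be effectively converted into an existential $\cL$-formula which is equivalent to it in $\Cper$.
\end{Theorem}
\begin{proof}
The theory $T$ is complete and recursively enumerable, and hence decidable. The functions of $\cL$ are given by the $\cL^+$-terms $G_\Theta(\theta x)$. This proves the first assertion.

By Proposition~\ref{mc}, every formula is equivalent modulo $T$ to an existential $\cL^+$-formula, and we find one by enumerating the consequences of $T$. We rewrite it so that the new symbols occur only in unnegated equations $y=f(x)$. We then replace these equations by the formulas of Lemma~\ref{definable}, with the value zero outside the unit polydisc.
\end{proof}

\begin{Corollary}\label{maincor}
Expand the valued field $\Ci$ by finitely many functions which are definable in $\Cper$ with parameters in $\overline K$. The resulting structure has a decidable theory. This applies to the exponentials and quasi-periodic functions of finitely many Drinfeld modules over $\overline K$, restricted to a disc $|z|\le|\theta|^N$, and to the period matrices of Proposition~\ref{periods}.
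\end{Corollary}
\begin{proof}
Let $\alpha$ be the finite tuple of parameters. A conjugate $\alpha'$ of $\alpha$ over $K$ is a conjugate over $K_\infty$ if and only if $|P(\alpha')|=|P(\alpha)|$ for all polynomials $P$ over $K$. Finitely many $P$ suffice, as there are finitely many $\alpha'$. So the set of conjugates over $K_\infty$ is defined by an $\cL_0$-formula $\chi$.

These conjugates are permuted transitively by the continuous automorphisms of $\Ci$ over $K_\infty$, and such automorphisms preserve $\Cper$. Hence $\varphi(\alpha)$ is equivalent to $\exists x\,(\chi(x)\wedge\varphi(x))$ for every formula $\varphi$, and Theorem~\ref{main} applies. The last assertion follows from Proposition~\ref{periods} and Example~\ref{drinfeld}.
\end{proof}

\begin{Remark}\label{final}\leavevmode
\begin{enumerate}
\item The restriction to a disc cannot be dropped. The kernel of $\exp_C$ is a free $A$-module of rank one, so
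\[
A=\{a\in\Ci:\forall z\ (\exp_C(z)=0\to\exp_C(az)=0)\}.
\]
The ring $A$ is undecidable by a theorem of R.~M.~Robinson~\cite{RRob}.
\item As a special case of Corollary~\ref{maincor}, one can decide the equality of two constants built from $K$ by field operations and by arbitrarily nested applications of $\exp_C$ and $\log_C$ on the unit disc.
\item Every complete algebraically closed extension of $K_\infty$ is a model of $T$. So all these fields have the same decidable $\cL$-theory.
\item Our algorithm searches for proofs and certificates, and we obtain no bound on its running time. The proof uses throughout that the field is algebraically closed, and it does not decide the theory of the local field $K_\infty$.
\end{enumerate}
\end{Remark}

\begin{thebibliography}{99}

\bibitem{ABP} G.~W. Anderson, W.~D. Brownawell and M.~A. Papanikolas, \emph{Determination of the algebraic relations among special $\Gamma$-values in positive characteristic}, Ann. of Math. \textbf{160} (2004), 237--313.

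\bibitem{Bautin} N.~N. Bautin, \emph{On the number of limit cycles which appear with the variation of coefficients from an equilibrium position of focus or center type}, Mat. Sb. \textbf{30} (1952), 181--196.

\bibitem{BG} A.~Berarducci and F.~Gallinaro, \emph{On the elementary theory of the real exponential field}, arXiv:2603.08365.

\bibitem{BNS} G.~Binyamini, D.~Novikov and F.~M. Saettone, \emph{Ax--Schanuel for the Drinfeld $j$-function}, arXiv:2609.37595.

\bibitem{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem{BP} W.~D. Brownawell and M.~A. Papanikolas, \emph{A rapid introduction to Drinfeld modules, $t$-modules, and $t$-motives}, in: $t$-Motives: Hodge structures, transcendence and other motivic aspects, EMS, 2020, 3--30.

\bibitem{Carlitz} L.~Carlitz, \emph{On certain functions connected with polynomials in a Galois field}, Duke Math. J. \textbf{1} (1935), 137--168.

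\bibitem{Chang} C.-Y. Chang, \emph{Linear independence of monomials of multizeta values in positive characteristic}, Compos. Math. \textbf{150} (2014), 1789--1808.

\bibitem{CP} C.-Y. Chang and M.~A. Papanikolas, \emph{Algebraic independence of periods and logarithms of Drinfeld modules}, J. Amer. Math. Soc. \textbf{25} (2012), 123--150.

\bibitem{CL1} R.~Cluckers and L.~Lipshitz, \emph{Fields with analytic structure}, J. Eur. Math. Soc. \textbf{13} (2011), 1147--1223.

\bibitem{CL2} R.~Cluckers and L.~Lipshitz, \emph{Strictly convergent analytic structures}, J. Eur. Math. Soc. \textbf{19} (2017), 107--149.

\bibitem{DvdD} J.~Denef and L.~van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. \textbf{128} (1988), 79--138.

\bibitem{Denis} L.~Denis, \emph{Ind\'ependance alg\'ebrique de logarithmes en caract\'eristique $p$}, Bull. Austral. Math. Soc. \textbf{74} (2006), 461--470.

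\bibitem{vdD} L.~van den Dries, \emph{On the elementary theory of restricted elementary functions}, J. Symbolic Logic \textbf{53} (1988), 796--808.

\bibitem{Fernandes} G.~Fernandes, \emph{M\'ethode de Mahler en caract\'eristique non nulle: un analogue du th\'eor\`eme de Ku.~Nishioka}, arXiv:1707.08033.

\bibitem{Heintz} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.

\bibitem{Kowalski} P.~Kowalski, \emph{From Ax--Schanuel to green fields in positive characteristic}, arXiv:2612.38613.

\bibitem{LR} L.~Lipshitz and Z.~Robinson, \emph{Rings of separated power series and quasi-affinoid geometry}, Ast\'erisque \textbf{264} (2000).

\bibitem{MW} A.~Macintyre and A.~J. Wilkie, \emph{On the decidability of the real exponential field}, in: Kreiseliana, A K Peters, 1996, 441--467.

\bibitem{Mariaule} N.~Mariaule, \emph{$p$-adic exponential ring, $p$-adic Schanuel's conjecture and decidability}, arXiv:1408.0900.

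\bibitem{Matsumura} H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{Pap} M.~A. Papanikolas, \emph{Tannakian duality for Anderson--Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. \textbf{171} (2008), 123--174.

\bibitem{Pellarin} F.~Pellarin, \emph{Aspects de l'ind\'ependance alg\'ebrique en caract\'eristique non nulle}, S\'eminaire Bourbaki, Ast\'erisque \textbf{317} (2008), 205--242.

\bibitem{ARob} A.~Robinson, \emph{Complete theories}, North-Holland, 1956.

\bibitem{RRob} R.~M. Robinson, \emph{Undecidable rings}, Trans. Amer. Math. Soc. \textbf{70} (1951), 137--159.

\bibitem{Tarski} A.~Tarski, \emph{A decision method for elementary algebra and geometry}, 2nd ed., University of California Press, 1951.

\bibitem{Wilkie} A.~J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

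\end{thebibliography}

\end{document}
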